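# Correlated equilibrium requires near-quadratic communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two players each know only their own payoff matrix in an $N\times N$ game. We prove that finding a correlated equilibrium to inverse-polynomial accuracy requires $N^{2-o(1)}$ bits of randomized communication. The previous lower bound was $\Omega(N)$. Up to a factor $N^{o(1)}$, no protocol improves on sending an entire payoff matrix. In contrast, iterated elimination of strictly dominated strategies needs only $O(N\log N)$ bits.

## 1. Introduction

Witzel, Apt and Zvesper [WAZ] study players who initially know only their own preferences and who communicate truthfully. They ask which conclusions about rational play such players can reach. Their solution concept is iterated elimination of strictly dominated strategies (IESDS), which is justified by common knowledge of rationality.

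For two players with $N$ actions each, IESDS is cheap. The players announce their own actions as these become dominated, using $O(N\log N)$ bits (see [CS]). Adding a common prior to common knowledge of rationality gives correlated equilibrium [Au]. Can this also be reached with much less communication than full disclosure of preferences? We show that it cannot.

Alice holds $A\in[0,1]^{N\times N}$ and Bob holds $B\in[0,1]^{N\times N}$. A distribution $\mu$ on pairs of actions is an *$\varepsilon$-correlated equilibrium* ($\varepsilon$-CE) if every map $\phi:[N]\to[N]$ satisfies
$$\sum_{u,v}\mu(u,v)\bigl(A(\phi(u),v)-A(u,v)\bigr)\le\varepsilon,$$
and likewise for Bob. We take payoffs to be multiples of $N^{-10}$, so $O(N^2\log N)$ bits always suffice.

**Theorem 1.** *For every $\delta>0$ and all sufficiently large $N$, every public-coin protocol after which Bob outputs an $N^{-10}$-CE with probability at least $2/3$ communicates at least $N^{2-\delta}$ bits in the worst case.*

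The protocol may use any number of rounds, and Bob may output any distribution. Alice need not learn it. The bound is not caused by the length of the answer: a rounded Nash equilibrium is an $N^{-10}$-CE that can be described and verified with $O(N\log N)$ bits.

### Previous results

The communication complexity of game solutions was introduced in [CS] and developed in [HM]; see the survey [Ba]. Babichenko and Rubinstein [BR] posed the problem for two-player approximate correlated equilibrium. To my knowledge, the best bounds are the following.

| Problem | Communication | Source |
|---|---|---|
| $\varepsilon$-Nash, small constant $\varepsilon$ | $N^{2-o(1)}$ | Göös and Rubinstein [GR] |
| $\varepsilon$-CE | at most $(\log N)^{O(1/\varepsilon)}$ | Peng and Rubinstein [PR] |
| $1/\mathrm{poly}(N)$-CE | $\Omega(N)$, even for 0/1 payoffs | Ganor and Karthik [GK] |
| $1/\mathrm{poly}(N)$-CE | $N^{2-o(1)}$ | **Theorem 1** |

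At inverse-polynomial accuracy, correlated and Nash equilibria therefore have the same communication complexity up to a factor $N^{o(1)}$. Any procedure that exchanges $N^{1+o(1)}$ bits per round, such as mixed strategies or payoff vectors, needs $N^{1-o(1)}$ rounds.

Recent work proves computational hardness for correlated equilibria that are *required* to be sparse [ADF, Go]. We impose no such requirement. We derive a structural restriction from the bound on communication.

### Outline and credits

The proof has three parts.

1. We define a problem that needs nearly $N^2$ bits of communication: find the end of a long line whose points have short, verifiable labels (Section 3).
2. We build games in which an equilibrium of rank $T$ reveals nearly $TN$ of Alice's private bits. A cheap protocol must therefore output an equilibrium of low rank (Section 4).
3. We show that, in a low-rank equilibrium, an action of about $\log N$ bits can stand for a much longer history. This lets the players verify labels inside the game. We then design incentives so that every low-rank equilibrium reveals the end of the line (Sections 5–7).

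The line problem is a version of Sink-of-Verifiable-Line [AKV, BPR], and our checkpoints are inspired by [Be]. Section 4 adapts the generalized matching-pennies gadget [DGP] and uses a dual argument in the style of [HS, My]. Only two external theorems are used, and both are stated next.

## 2. Conventions and cited theorems

Fix an integer $K\ge4$, let $d\to\infty$, and put $m=Kd$. Let $N\ge2^{m+13d}$.

We use parameters $q=d^{-a_1}$ and $\zeta=d^{-a_2}$. Constants written $O(1)$ may depend on $K$, but not on $a_1,a_2$. The notation $\mathrm{poly}(d)$ may depend on all three. A quantity is

- *negligible* if it is at most $2^{-\Omega(d)}$;
- *tiny* if it is at most $\zeta(d/q)^{O(1)}$;
- *small* if it is at most $q\,d^{O(1)}$ plus a tiny quantity.

Each class is closed under sums of $d^{O(1)}$ uniformly bounded terms. A tiny quantity divided by $q$ is tiny. We nest these operations only $O(1)$ times. Choosing first $a_1$ and then $a_2$ large enough therefore makes every small quantity below $o(1)$.

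**Lifting** [CFK, main theorem]. Let $S$ be a search problem on $n$ bits. Replace each input bit by the inner product modulo 2 of two $c\log n$-bit strings, one held by each player, where $c$ is a sufficiently large constant. The resulting problem has randomized communication complexity $\Omega(R-O(1))$ at error $2/5$, where $R$ is the randomized query complexity of $S$ at error $1/2$.

**Linear lossless condensers** ([GUV]; linear version in [Ch, Corollary 2.23] and [CI]). For each $1\le k\le d^2$ there is a family of $\mathrm{poly}(d)$ linear maps on $\mathbb F_2^{d^2}$, with output length at most $(1+1/K)k+o(d)$, such that a uniformly random member $\Lambda$ satisfies
$$\mathbb E|\Lambda(S)|\ge(1-\zeta)|S|\qquad\text{whenever }|S|\le2^k.$$

We call $\Lambda$ a *$k$-hash*. Shorter inputs are padded with zeros. Two distinct inputs collide with probability at most $2\zeta$.

Suppose that $S$ has nonnegative weights and is listed in order of nonincreasing weight. Call an element *beaten* if an earlier element has the same hash. Among the first $j$ elements, at most $\zeta j$ are beaten in expectation. Summation by parts gives
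$$\mathbb E[\text{weight of beaten elements}]\le\zeta\cdot\text{weight}(S).\tag{1}$$

## 3. A hard problem with short certificates

Put $L=2m-d$, $H=2^L-1$ and $w=2K+1$. The input consists of $w$ arrays, each with $2^{2m}$ cells.

A *label* $W$ consists of one address in each array. We also view it as $D=2Kw$ blocks $W[1],\dots,W[D]$ of $d$ bits. The XOR of its $w$ cells is parsed as
$$(\mathrm{time}(W),\ \mathrm{next}(W),\ \mathrm{check}(W)),$$
with fields of $L$, $2mw$ and $2mw+10$ bits.

We are promised that $\mathrm{check}(W)=0$ exactly for labels $W_1,\dots,W_H$, where $W_1$ is fixed and public, $\mathrm{time}(W_t)=t$, and $\mathrm{next}(W_t)=W_{t+1}$ for $t<H$. The task is to find $W_H$. Outside the promise, any answer is allowed. Let LINE be the two-party problem obtained by lifting.

**Lemma 2.** *Solving LINE with error $2/5$ requires $\Omega(2^{2m-d})$ bits.*

*Proof.* It suffices to prove an $\Omega(H)$ query bound at error $1/2$.

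Choose $W_2,\dots,W_H$ successively. Each address is uniform among those not yet used in its array. Fill the cells uniformly, subject to the XOR at $W_t$ being $(t,W_{t+1},0)$, with $W_{H+1}=W_1$. The XOR at every other label is uniform. There are $2^{2mw}$ labels, so the promise holds with probability at least $1-2^{-10}$.

Consider a deterministic algorithm that reads at most $H/2$ cells, including those of its output. Given the labels, each new answer is uniform unless it *completes* some $W_t$, meaning that it reads the last unread cell of $W_t$.

Compare this with an experiment in which labels are disclosed in order, starting with $W_1$. All new answers are uniform, except when the most recently disclosed label $W_t$ is completed. We then disclose $W_{t+1}$ and give the required answer. When the algorithm stops, we disclose the remaining labels. The experiment *fails* if a label is already complete when it is disclosed.

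The two processes can be coupled to agree unless the experiment fails. At its disclosure, each address is uniform on at least $2^{2m-1}$ values, given the past. The failure probability is therefore at most
$$H\,(H/2^{2m})^w\le2^{2Kd-wd}=2^{-d}.$$
Without failure, labels are completed in order, so the algorithm cannot complete $W_H$. Yao's principle finishes the proof. ∎

A *table circuit* is a Boolean circuit with public wiring, depth $O(1)$ and size $d^{O(1)}$. Each gate has at most $2m$ inputs and computes an arbitrary function known to a publicly designated player, its *owner*.

On an instance of LINE, a table circuit can compute $\mathrm{next}(W)$ and the bit
$$\mathrm{valid}(t,W)=\mathbf 1[\mathrm{check}(W)=0,\ \mathrm{time}(W)=t]=\mathbf 1[W=W_t].$$
The first layer looks up each player's input bits at the addresses in $W$. The remaining layers compute ANDs, XORs and comparisons of $O(d)$ bits.

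## 4. Cheap protocols give low-rank solutions

### Programs

A *program* has a collection $r$ of independent uniform *seeds* and a rooted tree of *agents* for each player. Each agent $g$ has the following data.

- It *sees* a set of seeds, including all those seen by its parent.
- Its *state* is a pair (memory, choice), drawn from a product of finite sets. Roots have one state and see no seeds.
- Its memory is a specified function of its parent's state and the seeds it sees.
- For each agent $h$ of the other player, it has a payoff function $\pi_{gh}$ of $r$ and the two states.

Payoff functions are known to their owner, and everything else is public. We require $d^{O(1)}$ agents, at most $2^{m+12d}$ states per agent, and payoffs bounded by $\mathrm{poly}(d)$. Each agent may see $O(1)$ seeds, each with $\mathrm{poly}(d)$ values.

A *solution* assigns a distribution $P^r_{gh}$ on pairs of states to every $r$ and every pair $g,h$ of opposing agents. This distribution depends only on the seeds seen by $g$ or $h$. Three conditions must hold.

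**(S1) Consistency.** Let $g'$ be a child of $g$, for either player. The law of (memory of $g'$, state of $h$) under $P^r_{g'h}$ is negligibly far, in total variation, from the law computed from $P^r_{gh}$.

**(S2) Obedience.** Replacing the choice of $g$ by any function of its state and the seeds it sees increases $\sum_h\mathbb E_r\mathbb E_{P^r_{gh}}\pi_{gh}$ by at most a negligible amount.

**(S3) Low rank.** Each matrix $P^r_{gh}$ is within $N^{-2}$, in the entrywise norm $\|\cdot\|_1$, of a matrix of rank at most $2^m$.

**Proposition 3.** *Suppose a protocol as in Theorem 1 uses $C\le2^{2m}$ bits. Then, for every program, Bob can obtain a solution with probability at least $2/3-o(1)$ using $C$ bits.*

*Proof.* We construct a game and read a solution from the protocol's output.

**The game.** Replace each agent by one *copy* for each value of the seeds it sees. Each player's copies form a tree of size $\mathrm{poly}(d)$. Let $|g|$ be the size of the subtree rooted at a copy $g$.

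A *node* is a pair (copy, memory). An *action* is a node together with a choice. Add dummy nodes, each with one action, so that both players have the same number $n$ of nodes and Bob has $2^m$ disjoint pairs $k_i^+,k_i^-$ of dummies. Number each player's nodes $1,\dots,n$. Each player has at most $N$ actions.

For an action $v$ of Bob in a copy $h$, define a distribution $Q_0(v,\cdot)$ on his nodes. For each child $h'$ of $h$, put mass $|h'|/|h|$ on the node of $h'$ whose memory is prescribed by $v$. Put the remaining mass on the root. A dummy action puts all its mass on the root.

Alice privately draws independent uniform signs $s_{vi}$. Set $R(v,k_i^\pm)=(1\pm s_{vi}/2)/n$, and $R(v,k)=1/n$ for all other $k$. With $\eta=1/N$, put
$$Q=(1-\eta)Q_0+\eta R,\qquad F(v,k)=\mathbf 1[\mathrm{node}(v)=k]-Q(v,k).$$
Define $Q',F'$ in the same way for Alice's actions, with $R\equiv1/n$. Let
$$A_0(u,v)=F(v,\mathrm{node}(u)),\qquad B_0(u,v)=-F'(u,\mathrm{node}(v)).$$

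Let $Z_A$ and $Z_B$ be the sums of $|g|$ over each player's copies, and put $\gamma_{gh}=Z_AZ_B/(|g||h|)$. For actions $u,v$ in copies $g,h$, define
$$A_1(u,v)=\theta\,\gamma_{gh}\,\mathbb E_r\bigl[\mathbf 1[r\text{ agrees with both copies}]\ \pi_{gh}(r,u,v)\bigr].$$
Define $B_1$ symmetrically. Both vanish when a dummy is involved. Choose $\theta=N^{-8}/\mathrm{poly}(d)$ so that all entries of $A_1,B_1$ have absolute value at most $N^{-8}$.

The game is $(A_0+A_1,B_0+B_1)$. Each player can construct their own matrix, and Bob's does not depend on $s$.

Rescale payoffs from $[-2,2]$ to $[0,1]$, round them, and duplicate actions to reach size $N\times N$. Run the protocol and merge the duplicates. With probability at least $2/3$, Bob obtains an $N^{-9}$-CE $\mu$ of our game. Such a $\mu$ is a $\Delta$-CE of $(A_0,B_0)$ for $\Delta=3N^{-8}$.

**Flow conservation.** Put $a=\mu F$ and $a'=-\mu^{\mathsf T}F'$. All rows of $F,F',a,a'$ sum to zero, and
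$$\sum_{u,k}F'(u,k)a(u,k)+\sum_{v,k}F(v,k)a'(v,k)=0.$$
Let $M_u,M'_v$ be the row maxima of $a,a'$. The identity can be rewritten as
$$\sum_{u,k}Q'(u,k)\bigl(M_u-a(u,k)\bigr)+\sum_{v,k}Q(v,k)\bigl(M'_v-a'(v,k)\bigr)$$
$$=\sum_u\bigl(M_u-a(u,\mathrm{node}(u))\bigr)+\sum_v\bigl(M'_v-a'(v,\mathrm{node}(v))\bigr).$$

The right side is the sum of the players' best deviation gains in $(A_0,B_0)$, so it is at most $2\Delta$. Every entry of $Q,Q'$ is at least $\eta/(2n)$, so the left side is at least $\frac\eta2(\sum_uM_u+\sum_vM'_v)$. A zero-sum row has $\ell_1$ norm at most $2n$ times its maximum. Hence
$$\|\mu F\|_1+\|\mu^{\mathsf T}F'\|_1\le8n\Delta/\eta\le24N^{-6}.\tag{2}$$

Replacing $Q,Q'$ by their unperturbed versions changes the left side of (2) by at most $4\eta$. The dummy columns then show that dummies have total mass $O(1/N)$.

Let $\mu_{gh}$ be the block of $\mu$ belonging to two copies. The other non-root columns say that the matrices $\gamma_{gh}\mu_{gh}$ satisfy (S1) with error $\mathrm{poly}(d)/N$. Their total masses therefore agree up to such an error. Since $\sum_{g,h}1/\gamma_{gh}=1$, each has mass $1\pm\mathrm{poly}(d)/N$. Normalize them to obtain $P^r_{gh}$. This proves (S1).

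**Obedience.** Changing a choice within a node leaves the player's own payoff in $(A_0,B_0)$ unchanged. By the definition of $A_1,B_1$, condition (S2) holds with error $N^{-9}/\theta+\mathrm{poly}(d)/N$, which is negligible.

**Rank.** Let $s_i$ be the vector $(s_{vi})_v$. Then
$$a(u,k_i^+)-a(u,k_i^-)=\mu(u,k_i^+)-\mu(u,k_i^-)-\frac\eta n(\mu s_i)(u).$$
If the same $\mu$ is an $N^{-9}$-CE for two sign matrices $s,s'$, then (2) gives
$$\|\mu(s_i-s'_i)/2\|_1\le\rho:=24N^{-4}\qquad\text{for every }i.\tag{3}$$

Call a set $I$ of columns of $\mu$ *independent* if $\|\mu y\|_1>\rho$ for every nonzero $\{0,\pm1\}$-vector $y$ supported on $I$. By (3), among the sign matrices for which $\mu$ is an $N^{-9}$-CE, the signs $s_{vi}$ with $v\notin I$ determine all the others. These matrices thus form at most a $2^{-|I|2^m}$ fraction of all sign matrices.

Fix the program and the protocol's coins. As $s$ varies, Bob has at most $2^C$ possible outputs. The probability that he outputs an $N^{-9}$-CE with an independent set larger than $2^m$ is therefore at most
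$$2^{C-(2^m+1)2^m}\le2^{-2^m}.$$

Otherwise, take a maximal independent set. Every other column is within $\rho$ of its span. So $\mu$ is within $N\rho=24N^{-3}$ of a matrix of rank at most $2^m$. Normalizing a block multiplies this error by at most $\mathrm{poly}(d)$. This proves (S3). ∎

It remains to build a program, from an instance of LINE, all of whose solutions reveal $W_H$.

## 5. Reasoning about solutions

Fix a solution of the program being described. All probabilities include averaging over $r$. Functions used only in the analysis, including deviations, may depend on the solution and on both players' inputs.

### Couplings

A solution specifies only pairwise distributions. They need not come from one joint distribution of all agents. We use the following substitute.

A *staircase* is a sequence of pairs of opposing agents that starts at the two roots. Each step replaces one agent by one of its children.

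**Lemma 4.** *For every staircase there is a joint distribution of $r$ and the states of its agents in which $r$ is uniform, every memory is computed from the parent's state, and every pair $(g,h)$ on the staircase has conditional law negligibly far from $P^r_{gh}$.*

*Proof.* When passing from $(g,h)$ to $(g',h)$, compute the memory of $g'$. Sample its choice from $P^r_{g'h}$, conditioned on that memory and the state of $h$. Choose arbitrarily if the condition has probability zero. By (S1), each step adds negligible error. ∎

We call this distribution a *coupling*. Up to negligible errors, which we now suppress, the following rules hold.

- An event determined by $r$ and one pair has the same probability in all couplings through that pair.
- An event determined by $r$ and one agent has the same probability in all couplings containing that agent.
- An agent may be replaced by a descendant that retains the fields on which the event depends.

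Nothing is assumed about pairs that are not on the staircase.

### Readers

An agent with only one choice is *passive*. We insert passive agents freely to update or erase fields of the memory.

Every other agent is a *reader*. Its choice $\beta$ lies in a set $\Sigma\cup\{\bot\}$, and it has a list of *offers*. An offer is a $(\Sigma\cup\{\bot\})$-valued function of the seeds, the reader's memory and the state of one opposing agent. Choosing $\bot$ pays $0$. Choosing $\beta\in\Sigma$ pays the number of offers equal to $\beta$, minus $q$. Terms that involve no opposing state are attached to the opposing root.

An offer $o$ is *refused* if $o\ne\bot$ and $\beta=\bot$.

**Lemma 5.** *Let $f$ be a $\Sigma$-valued function of a reader's memory and the seeds it sees. Put $e=\sum_o\Pr[o\notin\{f,\bot\}]$. Then $\Pr[\beta\notin\{f,\bot\}]\le e/q$, and each offer is refused with probability at most $q+e$.*

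*Proof.* Replacing every choice outside $\{f,\bot\}$ by $\bot$ gains at least $q\Pr[\beta\notin\{f,\bot\}]-e$. Replacing $\bot$ by $f$ gains at least $\Pr[o=f,\beta=\bot]-q$, for each $o$. Apply (S2). ∎

### Compressing histories

A *core* is a field of the memory. It is either *dead*, written $\bot$, or a triple (tags, digest, tail). Initially all three parts are empty. A dead core stays dead.

There are two operations on cores. The first *appends* bits to the tail, whose length will never exceed $2d$. In a coupling, the *history* of a live core is the string of all bits appended so far.

The second operation, a *seal*, acts on two opposing agents that carry cores and see the same seeds. Each gets a child called a *guard*. A guard is a reader with $\Sigma=\{\text{keep}\}$. It is offered "keep" exactly when the two cores are equal and alive.

If the guard chooses $\bot$, its core dies. Otherwise a passive child replaces its live core $x$ by
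$$(\text{old tags followed by }\tau(x),\ \Lambda(x),\ \text{empty tail}).$$
Here $\tau$ is a $\lceil\log d\rceil$-hash and $\Lambda$ is an $(m+d)$-hash. They are fresh seeds, common to both players, and are seen only by agents strictly below the guards.

**Lemma 6.** *Suppose two cores undergo corresponding appends of equal lengths and $O(1)$ common seals.*

*(a) Each guard refuses its offer with small probability.*

*(b) Immediately after a seal, both cores lie in $S\cup\{\bot\}$ except with negligible probability. The set $S$ depends only on the seeds seen, and $|S|\le2^{m+d}$.*

*(c) There is a function $\mathrm{hist}$, common to both players and depending only on the seeds seen, with the following property. In every coupling, the probability that a core $x$ is alive and has history different from $\mathrm{hist}(x)$ is tiny.*

*(d) The probability that corresponding guards keep different live cores with equal $\tau$-values is tiny. So is the probability that corresponding live cores differ but have equal tags and tails.*

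*Proof.* Part (a) is Lemma 5 with $e=0$.

(b) Fix a guard and the seeds it sees. Let $p(x)$ be the probability that it keeps the live core $x$. Let $M(x,y)$ be the probability that it does so while the opposing core is $y$. Put
$$S_0=\{x:\ p(x)\ge N^{-2},\ M(x,x)\ge q\,p(x)/2\}.$$
Values violating the first condition have total mass at most $1/N$. Switching to $\bot$ on values violating the second gains at least $q/2$ times their mass. By (S2), the kept mass outside $S_0$ is negligible on average over the seeds.

On $S_0\times S_0$, the matrix $M(x,y)/p(x)$ is substochastic. Its Frobenius norm is at most $\sqrt{|S_0|}$, and its trace is at least $q|S_0|/2$. The matrix $M$ is obtained from a matrix $P^r_{gh}$ by deleting and merging rows and columns. By (S3), the normalized matrix is thus within entrywise $\ell_1$ distance $1$ of a matrix of rank at most $2^m$.

The trace of a matrix is at most the square root of its rank times its Frobenius norm. Hence
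$$q|S_0|/2-1\le2^{m/2}\bigl(\sqrt{|S_0|}+1\bigr),$$
which gives $|S_0|\le36\cdot2^m/q^2$. The union $S_1$ of the two guards' sets has size at most $2^{m+d}$. Let $S$ be its image under the seal.

(c) Weight $S_1$ by the sum of the two guards' kept masses. These weights do not depend on $\Lambda$. Decode a digest as the unbeaten element of $S_1$ with that digest, or arbitrarily if there is none. By (1), a kept core is decoded incorrectly with tiny probability. This event depends only on $r$ and one guard, so the bound holds in every coupling. Compose the decoders for all the seals and concatenate the tails.

(d) The joint law of the guards does not depend on $\tau$, so the first probability is at most $2\zeta$. For the second, use a coupling through the guards of the last seal. Equal cores before that seal give equal digests afterwards. ∎

### Recovering a function from mixed hashes

**Lemma 7.** *Let $J=O(1)$. Let $X$ have a subprobability distribution on at most $2^{(J-2)d}$ points, and let $\sigma$ be a function. Obtain $Z_1,\dots,Z_J$ by applying independent $d$-hashes, independent of $X$, each to $X$ or to $\sigma(X)$ in a fixed pattern. Suppose at least one is applied to $\sigma(X)$. Then $\sigma(X)$ can be decoded from $Z_1,\dots,Z_J$ and the hash functions, with error at most $J\zeta+2^{-d}$.*

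*Proof.* Reorder so that $Z_J$ hashes $\sigma(X)$. For $j=0,\dots,J-1$ we maintain a set of *active* points, initially all of them. The invariant is that each class of active points with the same $(Z_1,\dots,Z_j)$ has mass at most $2^{-jd}$.

To pass to $j+1$, consider one class. Sort the possible arguments of the next hash by their mass in the class, and divide them into consecutive groups of $2^d$. Discard points whose argument is beaten within its group. By (1), the expected mass discarded over all classes is at most $\zeta$.

*Retire* the remaining points of the first group. For these points, $(Z_1,\dots,Z_{j+1})$ determines the argument, and hence $\sigma$. Each new active class contains at most one argument from each later group. That argument has at most $2^{-d}$ times the mass of the preceding group. Summing over groups proves the invariant.

At the end, each active point has mass at most $2^{-(J-1)d}$, so the active mass is at most $2^{-d}$. For retired points, $\sigma$ lies in a list of at most $J-1\le2^d$ values determined by $Z_1,\dots,Z_{J-1}$. By (1), $Z_J$ identifies the correct member, with additional error at most $\zeta$. ∎

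## 6. Evaluating circuits inside a solution

A gate can have $2m$ inputs, while an agent has only about $m$ bits of memory. We overcome this by splitting the gate's input between two opposing agents.

**Proposition 8.** *In the setting of Lemma 6, let $g_0,h_0$ carry Alice's and Bob's cores $X,Y$ immediately after a seal. Let $\mathcal C$ be a table circuit on histories with at most $d+1$ output bits. We can add $d^{O(1)}$ descendants of $g_0,h_0$, including an agent of Alice that retains $X$ and has a field $\mathrm{out}$, such that:*

1. *$\mathrm{out}=\bot$ if $X=\bot$, and $\Pr[\mathrm{out}\notin\{\mathcal C(\mathrm{hist}(X)),\bot\}]$ is tiny;*
2. *when this agent is paired with $h_0$, $\Pr[X=Y\ne\bot,\ \mathrm{out}=\bot]$ is small.*

*The new agents see $O(1)$ additional seeds and have states of at most $m+8d$ bits. Any other fields of $g_0,h_0$ may be carried along as well.*

*Proof.* Put $J=K+3$. All new agents see fresh $d$-hashes $\Lambda_1,\dots,\Lambda_{2J},\Gamma_1,\dots,\Gamma_J$. They all retain the tags of their player's core, or the fact that it is dead.

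Let $G$ be the event that both cores are alive and have equal tags. It is determined by any opposing pair of new agents. By Lemma 6(d), in a coupling through $(g_0,h_0)$, the event $G\cap\{X\ne Y\}$ has tiny probability.

Each new agent has a *content*, determined by its state. The content is $\bot$ if the core is dead or a new reader on the path to that agent chose $\bot$. Let $f$ be a function of a core $x$ and the seeds seen. An agent of Alice *holds* $f(x)$ if both of the following are true.

- In every coupling, its content lies outside $\{f(X),\bot\}$ with tiny probability.
- $\Pr[G,\ \text{content}=\bot]$ is small.

For Bob, use $Y$. Thus $g_0,h_0$ hold $x$. A passive child can apply a public function to a held value. We have two further rules, both valid for either player.

**Transfer rule.** Suppose $g$ holds $f(x)$ and an opposing agent $h$ holds $f'(x)$. Let $\phi$ be known to the owner of $g$. Suppose $\phi(f(X),f'(X))$ can be decoded from $f(X)$ and the seeds seen, with tiny error on live cores.

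Give $g$ a reader as a child. Its offer is $\phi$ of the two contents when $G$ holds and neither content is $\bot$. Then this reader, with its choice added to its content, holds $(f(x),\phi(f(x),f'(x)))$.

To see this, use a coupling through $(g_0,h_0)$ and $(g,h)$, ending at the reader and $h$. A non-$\bot$ offer differs from the decoder's value with tiny probability. By Lemma 5, so does a non-$\bot$ choice. The latter event concerns only the reader, so the first requirement follows in every coupling. On $G$, the new content is $\bot$ only if an old content is $\bot$ or the offer is refused. These events have small probability.

**Accumulation rule.** Suppose Bob has agents holding $(x,f_i(x))$ for $d^{O(1)}$ bits $f_i$. Alice can read these bits along a chain below $g_0$, retaining $X$ and updating an accumulator by public functions. The $i$th offer is the source's bit when $G$ holds and the source's content is not $\bot$. The last agent then holds $x$ together with the correct accumulator.

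Indeed, apply Lemma 5 to each reader with the function $f_i(X)$. Neither this function nor the offer depends on the accumulator. The errors along the chain therefore add, and are not repeatedly divided by $q$.

View each wire of $\mathcal C$ as a function $f$ of $x$, through $\mathrm{hist}$. We show by induction on depth that each player has an agent holding $(x,f(x))$.

**Input wires.** Each history bit was in the tail at some seal, say the $j$th. Give $g_0$ a reader as a child. Its offer is that bit of the core at Bob's $j$th guard, provided that this guard keeps a live core and the resulting tags equal the first $j$ tags of $X$.

Use a coupling through the two $j$th guards and then on to Alice's reader. By Lemma 6(c,d), a non-$\bot$ offer differs from the corresponding bit of $\mathrm{hist}(X)$ with tiny probability.

Next use a coupling in which Alice first reaches the reader and Bob then passes through his guard to $h_0$. On $G$ the offer is present. Lemma 5 now gives both requirements. Bob's construction is symmetric.

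**Gates.** Let $\sigma(x)\in\{0,1\}^{2m}$ be the padded input of a gate. Since the hashes are linear, the accumulation rule lets each player hold $(x,\Lambda_j\sigma(x))$ for every $j\le2J$. For $1\le j\le J$, put
$$V_j(x)=\bigl(\Lambda_1\sigma(x),\dots,\Lambda_j\sigma(x),\ \Gamma_{j+1}x,\dots,\Gamma_Jx\bigr).$$
Alice obtains $V_1(x)$ from $(x,\Lambda_1\sigma(x))$ by a passive step, erasing $x$.

Neither $\sigma$ nor the law of $X$ depends on the new seeds. By Lemmas 6(b) and 7, $V_j(X)$ determines $\sigma(X)$ with tiny error. Alice can therefore transfer $\Lambda_{j+1}\sigma(x)$ from Bob and erase $\Gamma_{j+1}x$. After $J-1$ such steps she holds
$$V_J(x)=(\Lambda_1\sigma(x),\dots,\Lambda_J\sigma(x)).$$
In the same way, Bob holds $(\Lambda_{J+1}\sigma(x),\dots,\Lambda_{2J}\sigma(x))$.

The linear map $(\Lambda_1,\dots,\Lambda_{2J})$ is injective on $\{0,1\}^{2m}$ except with tiny probability. This follows by applying Lemma 7, with $2J$ hashes, to the uniform distribution: a noninjective linear map forces decoding error at least $1/2$.

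Let $\phi$ take the two contents, select a preimage under this map if one exists, and apply the gate to it. The gate's owner knows $\phi$. By Lemma 7, the owner's half alone determines $\sigma$ of the owner's core with tiny error. So the transfer rule applies, and the owner holds the gate's value $f(x)$.

Transfer this value to a child of the other player's initial agent, and then back to a child of the owner's initial agent. These transfers are allowed because the initial agents hold $x$. Both players now hold $(x,f(x))$, completing the induction.

Finally, Alice accumulates the output bits. Each circuit layer uses $O(1)$ nested applications of the rules, and there are $O(1)$ layers. The error bounds follow.

A sealed core has at most $m+3d$ bits, and an accumulator has at most $2d$ bits. The values of $J+1$ $d$-hashes occupy at most $m+7d$ bits. This gives the stated size. ∎

## 7. Forcing the end of the line

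We index the line by a binary search tree. For a bit string $p$ with $|p|<L$, let $t(p)$ be the integer with binary expansion $p\,1\,0^{L-1-|p|}$. Write $W_p=W_{t(p)}$. Then $t(0^{L-1})=1$ and $t(1^{L-1})=H$. If $k=L-1-|p|\ge1$, then
$$t(p\,1\,0^{k-1})=t(p)+1,\qquad t(p\,0\,1^{k-1})+1=t(p).\tag{4}$$

Each player will descend the tree, turning right at $p$ exactly when they succeed in reading $W_p$. A verified label supplies both itself and its successor to the other player. We show that this forces both players to turn right at every level.

### The program

**Spines.** Each player has a path of agents, the *spine*, divided into levels $\ell=0,\dots,L-1$. Each level produces a bit $b_\ell$.

The *start agent* of level $\ell$ carries a core whose history, if alive, is the player's *position* $p=b_0\cdots b_{\ell-1}$. Its *key* is $\kappa=(\ell,\text{tags},\text{tail})$, or $\bot$ if the core is dead. Its *header* is $(\kappa,\kappa^0,\kappa^1)$. Here $\kappa^i$ is the key at the latest earlier level whose bit was $i$, or "none" if there is no such level. Two keys *match* if they are equal and are neither $\bot$ nor "none".

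Next come $D$ readers, with choices $\beta_1,\dots,\beta_D\in\{0,1\}^d\cup\{\bot\}$. They retain the core, the header, and a flag recording whether any choice at this level was $\bot$. Set $b_\ell=1$ if no choice was $\bot$, and $b_\ell=0$ otherwise.

The passive *end agent* carries the core, the header and $b_\ell$. To reach the next level, append $b_\ell$ to the core, and seal the two spines whenever the tails reach length $d$. There are at most $2K$ such seals.

**Certificates.** For each level, construct *Alice's certificate* as follows, and Bob's symmetrically. Start a new branch at each player's end agent. All agents on these branches retain their player's header and $b_\ell$. For $j=1,\dots,D$, perform three steps.

1. A reader of Bob is offered the choice $\beta_j$ from Alice's spine at this level, provided the keys match and his core is alive.
2. A reader of Alice is offered Bob's choice from step 1, provided the keys match and both cores are alive.
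3. Each player appends their choice to their core, or kills the core if the choice was $\bot$. The two branches are then sealed.

A live history now has the form $(p,W)$. For every $j$, apply Proposition 8 to the circuits computing
$$(\mathrm{valid}(t(p),W),\ W[j])\qquad\text{and}\qquad(\mathrm{valid}(t(p),W),\ \mathrm{next}(W)[j]).$$
Let $\mathrm{own}_j$ and $\mathrm{succ}_j$ be the respective output blocks if the output is present and its validity bit is $1$. Otherwise let them be $\bot$.

**Offers on the spine.** When its core is alive, spine reader $j$ at level $\ell$ receives the following offers.

- **(O1)** The opponent's $\mathrm{own}_j$ from level $\ell$, if their keys match.
- **(O2)** If $\ell=L-1$: the opponent's $\mathrm{succ}_j$ from each earlier level, if its key $\kappa$ matches the reader's $\kappa^1$.
- **(O3)** If $\ell<L-1$: the opponent's $\mathrm{succ}_j$ from level $L-1$, if its $\kappa^0$ matches the reader's $\kappa$.
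- **(O4)** If $\ell=L-1$ and the reader's $\kappa^1$ is "none": block $j$ of the public first label.

This completes the program. It has $d^{O(1)}$ agents, each seeing $O(1)$ seeds. A header has $3d+o(d)$ bits, so every state has at most $m+12d$ bits. The players' inputs enter only through the offers that evaluate their own gates. The requirements of Section 4 are therefore met.

### Analysis

By Lemma 6(c,d), the following holds in any coupling through two spine agents of the same level:

$(*)$ *Except with tiny probability, matching keys imply equal cores and equal positions.*

**Lemma 9 (soundness).** *Let $p$ be the position of the player concerned, at the level concerned. In every coupling, each of the following fails with tiny probability:*

- *$\mathrm{own}_j\in\{W_p[j],\bot\}$;*
- *if $t(p)<H$, then $\mathrm{succ}_j\in\{W_{t(p)+1}[j],\bot\}$;*
- *if spine reader $j$ has a live core, then $\beta_j\in\{W_p[j],\bot\}$.*

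*Proof.* The first two statements follow from Proposition 8(1), Lemma 6(c) and the promise of LINE. They do not depend on where the candidate $W$ came from, so the argument is not circular.

For the third, we check that a present offer equals $W_p[j]$ except with tiny probability. For (O1), use $(*)$. For (O2) and (O3), use a coupling through the start agents of the earlier of the two levels. By $(*)$, the positions there agree when the relevant keys match. The definitions of $\kappa^1,\kappa^0$ and equation (4) then show that the source's time is one less than the reader's. For (O4), the position is $0^{L-1}$.

By Lemma 6(c), we may replace $p$ by $\mathrm{hist}$ of the reader's core. Apply Lemma 5. ∎

Let $E_\ell$ be the event that the level-$\ell$ keys match and Alice's bit $b_\ell$ is $1$.

**Lemma 10 (completeness).** *Let $o$ be any output $\mathrm{own}_j$ or $\mathrm{succ}_j$ of Alice's level-$\ell$ certificate. Pair its agent with any agent of Bob that retains his level-$\ell$ key. Then $\Pr[E_\ell,\ o=\bot]$ is small. The symmetric statement also holds.*

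*Proof.* Consider Bob's reader in round $j$ of the certificate. Apply Lemma 5 with $f=W_p[j]$, where $p$ consists of the first $\ell$ bits of $\mathrm{hist}$ of his core. By $(*)$ and Lemmas 6(c) and 9, incorrect offers have tiny probability. His choice is therefore $f$ or $\bot$, except with tiny probability.

Use a coupling in which he reaches this reader first and Alice then traverses level $\ell$. On $E_\ell$, if his core is alive, his offer is present. Hence
$$\Pr[E_\ell,\ \text{his core is alive},\ \text{his choice is }\bot]$$
is small. Alice's certificate branch retains her part of $E_\ell$, so the same bound holds when his reader is paired with any agent on that branch.

Apply Lemma 5 to Alice's round-$j$ reader in the same way. Incorrect offers again have tiny probability. So her choice is the correct block or $\bot$ except with tiny probability, and she refuses her offer with small probability.

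Now use a coupling that advances the two branches in step, passing through each pair of corresponding readers and guards. On $E_\ell$, the cores start equal and alive, except with tiny probability. If they are equal and alive before round $j$, then both players append $W_p[j]$ and both guards keep, outside an event of small probability.

After all $D$ rounds, therefore, the cores are equal and alive with history $(p,W_p)$, outside a small-probability part of $E_\ell$. Extend the coupling to Alice's output agent. Proposition 8 and Lemma 6(c) show that the output is present and has validity bit $1$, again up to small probability. Finally, the event in the statement depends on Bob's state only through his key. ∎

**Lemma 11 (agreement).** *At each level, the two end agents have matching keys and equal bits, except with small probability.*

*Proof.* Let Alice reach her end agent before Bob traverses level $\ell$. If $E_\ell$ holds and Bob's bit is $0$, then one of his readers chooses $\bot$.

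Fix such a reader $j$. The event that $E_\ell$ holds and this reader chooses $\bot$ depends on Alice only through her header and bit. We may therefore replace her end agent by her $\mathrm{own}_j$ agent. On this event, either $\mathrm{own}_j=\bot$ or Bob refuses (O1). Both cases have small probability, by Lemma 10 and by Lemma 5 as applied in Lemma 9.

Summing over $j$ and using symmetry, the probability that the keys match but the bits differ is small, uniformly in $\ell$.

If the keys match and the bits agree, then the next keys match, outside an event of small probability. This follows from $(*)$ and Lemma 6(a), in a coupling that advances the spines in step. The keys match at level $0$, and the errors add over the $L$ levels. ∎

**Lemma 12 (progress).** *Except with small probability, Alice's choices at level $L-1$ are $\beta_j=W_H[j]$ for all $j$.*

*Proof.* We first show that Bob's last bit is $1$, except with small probability. Fix his reader $j$ at level $L-1$. By Lemma 11, its core is alive except with small probability. If its $\kappa^1$ is "none", then choosing $\bot$ refuses (O4), which has small probability.

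Suppose instead that $\kappa^1$ comes from level $\ell<L-1$. Use a coupling through the end agents of level $\ell$. Continue first to Alice's $\mathrm{succ}_j$ agent of that level, and then to Bob's reader. Bob's bit at level $\ell$ was $1$. By Lemmas 11 and 10, outside an event of small probability, the keys there match, Alice's bit is also $1$, and $\mathrm{succ}_j\ne\bot$. Choosing $\bot$ then refuses (O2), which has small probability.

Summing over $\ell$ and $j$ proves the claim. By symmetry it also holds for Alice. Lemmas 11 and 10 now show that each of Alice's outputs $\mathrm{succ}_j$ at level $L-1$ is $\bot$ with small probability.

Next fix $\ell<L-1$, and consider the event that Alice's $\kappa^0$ at level $L-1$ is a live key of level $\ell$. Use a coupling through the end agents of level $\ell$ and then on to Alice's last end agent. By Lemma 11, the probability of this event is at most a small quantity plus
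$$\Pr[\text{her }\kappa^0\text{ matches Bob's level-}\ell\text{ key, and Bob's bit }b_\ell\text{ is }0].$$

This probability concerns only the final pair of that coupling. Evaluate it instead in a coupling in which Alice moves first. It is at most
$$\sum_j\Pr[\text{her }\kappa^0\text{ matches his key, and his level-}\ell\text{ reader }j\text{ chooses }\bot].$$
In term $j$, replace Alice's end agent by her $\mathrm{succ}_j$ agent at level $L-1$, which retains her header. Either that output is $\bot$ or Bob refuses (O3). Each term is therefore small.

Sum over $\ell$. Except with small probability, Alice's last core is alive, her $\kappa^0$ is "none", and her last bit is $1$. Her position is then $1^{L-1}$ and none of her last choices is $\bot$. Lemma 9 completes the proof. ∎

## 8. Proof of Theorem 1

Given $\delta>0$, choose $K\ge4$ with $(2K-1)/(K+13)>2-\delta$. Choose $a_1,a_2$ as in Section 2. For large $N$, put $d=\lfloor\log_2N/(K+13)\rfloor$, so that $N\ge2^{m+13d}$.

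Suppose a protocol uses $C\le2^{2m}$ bits. Given an instance of LINE, the players construct the program of Section 7 without communicating. By Proposition 3, Bob obtains a solution with probability at least $2/3-o(1)$.

For each $j$, he computes from that solution the most likely value of Alice's choice $\beta_j$ at level $L-1$. By Lemma 12, this value is $W_H[j]$. He announces $W_H$ using $O(d)$ further bits. This solves LINE with error below $2/5$, so Lemma 2 gives $C=\Omega(2^{2m-d})$.

The same bound is immediate if $C>2^{2m}$. In either case,
$$C=\Omega\bigl(N^{(2K-1)/(K+13)}\bigr),$$
which exceeds $N^{2-\delta}$ for large $N$. ∎

**Scope.** The exponent $10$ in the accuracy has not been optimized. The theorem concerns protocols after which a player knows the equilibrium distribution. It does not cover protocols that only sample one action pair from an equilibrium. It also does not cover coarse correlated equilibria, because the proof uses deviations that depend on the recommended action.
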